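# Class numbers of totally real cubic orders, and periodic tori counted by volume

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the sum of the class numbers of the totally real cubic orders of regulator at most $x$ is asymptotic to $Ce^{3\sqrt x}/x$, with an explicit constant $C$. This carries the theorems of Sarnak and of Deitmar and Hoffmann beyond unit rank one. It also gives the asymptotic number of compact diagonal orbits in $\mathrm{PGL}_3(\mathbb R)/\mathrm{PGL}_3(\mathbb Z)$ ordered by volume.

## 1. Introduction

For an order $O$ in a number field, let $D(O)$ be its discriminant and $R(O)$ its regulator. Let $h(O)$ be the number of homothety classes of lattices whose multiplier ring is exactly $O$. This is the class number that counts conjugacy classes of integer matrices. Orders and fields are counted up to isomorphism.

Sarnak [16] proved that $\sum_{R(O)\le x}h(O)\sim e^{2x}/2x$ for real quadratic orders. Deitmar and Hoffmann [8] proved that the sum over complex cubic orders is asymptotic to $e^{3x}/3x$. They raise the question of other signatures, and explain that their method counts units rather than orders and is therefore confined to unit rank one.

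The first case of higher rank is that of totally real cubic orders. Geometrically, one must count periodic tori by volume. Dang, Gargava and Li [2] list this problem as one of the two natural higher rank extensions of the prime geodesic theorem. To my knowledge, the best previous results are the following.

- Oh [14] proved that there are finitely many tori of bounded volume.
- The higher rank prime geodesic theorems of Deitmar [6], Deitmar–Gon–Spilioti [7] and Dang–Li [3] count pairs consisting of a torus and a period, ordered by the period. They do not determine the count by volume.
- Shanks's simplest cubic fields [17] and the Brauer–Siegel theorem give the lower bound $e^{(3-o(1))\sqrt x}$. Counting shortest periods gives the upper bound $e^{(4+o(1))\sqrt x}$.

Thus even the exponent was undetermined. From now on, a global *order* is an order in a totally real cubic field.

**Theorem 1.** *There is a constant $C>0$, given by (1.1), such that*
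$$\sum_{R(O)\le x}h(O)=C\,\frac{e^{3\sqrt x}}{x}\bigl(1+O(x^{-1/2})\bigr).$$
*The same holds, with another positive constant, for $|\mathrm{Pic}\,O|$ in place of $h(O)$.*

A *periodic torus* is a compact orbit of the diagonal group in $\mathrm{PGL}_3(\mathbb R)/\mathrm{PGL}_3(\mathbb Z)$. Its periods form a lattice in $\mathfrak a=\{v\in\mathbb R^3:\sum v_i=0\}$. Its volume is the covolume of that lattice for the measure $dv_1dv_2$.

**Theorem 2.** *The number of periodic tori of volume at most $x$ is*
$$C_{\rm tor}\,\frac{e^{3\sqrt x}}{x}\bigl(1+O(x^{-1/2})\bigr),$$
*with $C_{\rm tor}>0$ given by (1.1). For every neighbourhood of the homothety class of the hexagonal lattice $\mathfrak a\cap\mathbb Z^3$ there is $\eta>0$ such that all but $O(e^{(3-\eta)\sqrt x})$ of these tori have their period lattice in that neighbourhood.*

So the shapes of periodic tori, although dense [2], concentrate at one point when the tori are ordered by volume.

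For maximal orders we need a squarefree sieve. Let SF($d$) be the statement that every irreducible integer polynomial of degree $d$ with no fixed prime-square divisor takes squarefree values with the density predicted by the usual Euler product. This is classical for $d\le2$ and due to Hooley [13] for $d=3$. For $d=4$ it follows from the abc conjecture [12], and an unconditional proof is announced in the preprint [15].

**Theorem 3.** *Let $K$ range over totally real cubic fields.*

*(a) We have $\sum_{R_K\le x}h_K\asymp e^{3\sqrt x}/x$. The sum over cyclic fields alone is asymptotic to a positive constant times $e^{3\sqrt x}/x$.*

*(b) Given SF(4), the full sum is asymptotic to a positive constant times $e^{3\sqrt x}/x$.*

Only Theorem 3(b) uses SF(4).

### The constants

Call $\mathbf a=(a_0,a_1,a_2)\in\mathbb Z^3$ *admissible* if its entries are pairwise coprime and
$$P=P(\mathbf a):=a_0a_1a_2>0,\qquad P\mid a_0^3+a_1^3+a_2^3 .$$
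Fix integers $b_1,b_2$ with $a_0+a_1b_1+a_2b_2=0$. Put $\ell_1=b_1+a_2X$ and $\ell_2=b_2-a_1X$, so that $a_0+a_1\ell_1+a_2\ell_2=0$. By Lemma 6, the monic integer cubics $g$ for which $\ell_1,\ell_2$ have norm $1$ in $\mathbb Z[X]/(g)$ form a progression
$$g_t=g_0-t\ell_1\ell_2,\qquad t\in\mathbb Z .$$

For a global or $p$-adic cubic order $O$, put $\gamma_p(O)=2$ if $O/pO\cong\mathbb F_p[X,Y]/(X,Y)^2$, and $\gamma_p(O)=1$ otherwise. Define $\beta(\mathbf a)=\prod_p\beta_p(\mathbf a)$, where
$$\beta_p(\mathbf a)=\Bigl(1-\frac1p\Bigr)\int_{\mathbb Z_p}\ \sum_{O\supseteq\mathbb Z_p[X]/(g_t)}\frac{\gamma_p(O)}{[O:\mathbb Z_p[X]/(g_t)]}\prod_{\mathfrak p\subset O}\Bigl(1-\frac1{N\mathfrak p}\Bigr)^{-1}dt .$$
Here $O$ runs over $\mathbb Z_p$-orders in $\mathbb Q_p[X]/(g_t)$, and $\mathfrak p$ over maximal ideals.

For $\mathbf a=(1,1,1)$ we obtain Shanks's polynomials $X^3-nX^2-(n+3)X-1$. Their rings have the automorphism $\sigma:X\mapsto-1-1/X$ of order three. Define $\beta^{\rm cyc}$ like $\beta(1,1,1)$, but using only $\sigma$-stable orders. Then
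$$C_{\rm tor}=\frac16\sum_{\mathbf a\ \rm admissible}\frac{\beta(\mathbf a)}{(a_0a_1a_2)^2},\qquad C=\frac{C_{\rm tor}}6+\frac{\beta^{\rm cyc}}{18}.\tag{1.1}$$
We show that $\beta(\mathbf a)\asymp1$, so the series converges. For Picard groups, replace every $\gamma_p$ by $1$, here and in the proofs.

### Method and notation

The main step is Proposition 11: almost every ideal class belongs to an order with fundamental units $u,w$ satisfying a relation $a_0+a_1u+a_2w=0$ with small coefficients. We then average the class number formula over the families $g_t$. Families of this kind are constructed in [5] and in earlier work cited there. The new point is that they account for the whole sum asymptotically.

Throughout, $T=e^{\sqrt x}$ is large. Let $U(O)\cong\mathbb Z^2$ be the group of units of norm $1$. Write $u^{(j)}$ for the real conjugates of $u$, and put
$$\operatorname{Log}u=(\log_T|u^{(j)}|)_j\in\mathfrak a,\qquad \|v\|=\max_i v_i-\min_i v_i .$$
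The lattice $\operatorname{Log}U(O)$ has covolume $R(O)/x$. The Vandermonde formula gives
$$\sqrt{D(O)}\le\sqrt{\operatorname{disc}u}\le 8T^{\|\operatorname{Log}u\|}\qquad(1\ne u\in U(O)).\tag{1.2}$$
We use the divisor bound freely.

## 2. Class numbers and overorders

Put $\gamma(O)=\prod_p\gamma_p(O)$ and $L(s,O)=\zeta(s)^{-1}\prod_{\mathfrak p\subset O}(1-N\mathfrak p^{-s})^{-1}$. This differs from $\zeta_K(s)/\zeta(s)$ only at primes dividing $[O_K:O]$.

**Lemma 4.** *We have $h(O)R(O)=\frac14\gamma(O)\sqrt{D(O)}\,L(1,O)$. In particular $h(O)\ll_\varepsilon D(O)^{1/2+\varepsilon}$.*

*Proof.* We first recall a local classification that goes back to Faddeev. Let $I$ be a $\mathbb Z_p$-lattice with multiplier ring $O_p$. Then $O/pO$ acts faithfully on the three-dimensional space $\bar I=I/pI$.

If $\gamma_p(O)=1$, then $O/pO$ is a product of local rings with principal maximal ideals. A faithful module contains a copy of such a ring, so $I\cong O_p$ by Nakayama's lemma.

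If $\gamma_p(O)=2$, the maximal ideal $\mathfrak m$ of $O/pO$ embeds in $\operatorname{Hom}(\bar I/\mathfrak m\bar I,\mathfrak m\bar I)$, and both spaces have dimension two. According as $\dim\mathfrak m\bar I$ is $2$ or $1$, either $\bar I$ or its dual is cyclic. So $I$ is isomorphic to $O_p$ or to its dual, and these two are not isomorphic.

There are thus $\gamma(O)$ genera of lattices, each with $|\mathrm{Pic}\,O|$ classes. Now use the standard formulas
$$|\mathrm{Pic}\,O|\,R(O)=h_KR_K\prod_p[O_{K,p}^\times:O_p^\times],\qquad h_KR_K=\tfrac14\sqrt{D_K}\,L(1,O_K).$$
Comparison of additive Haar measures shows that the product equals $[O_K:O]L(1,O)/L(1,O_K)$. The upper bound follows from $R(O)\gg1$ and $L(1,O_K)\ll D_K^\varepsilon$. ∎

**Lemma 5.** *Let $u$ have minimal polynomial $f$ of degree three, and let $O\supseteq\mathbb Z[u]$ be an order with $[O:\mathbb Z[u]]=M$. There are positive integers $n\mid q$ and an integer $0\le r<q$ with*
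$$M=n^2q,\qquad q^2\mid f(r),\qquad q\mid f'(r),$$
*such that $(f,n,q,r)$ determines $O$. In particular $M^{1/3}\le q\le M$. There are $O_\varepsilon(M^{1/3+\varepsilon})$ overorders of index $M$, and*
$$\sum_{O\supseteq\mathbb Z[u]}[O:\mathbb Z[u]]^{-1/2}\ll_\varepsilon(\operatorname{disc}u)^\varepsilon.\tag{2.1}$$

*Proof.* Choose a basis $1,\alpha,\alpha'$ of $O$ with $u=r+n\alpha$ and $n\ge1$. After translating $\alpha,\alpha'$ by integers we may assume $\alpha\alpha'\in\mathbb Z$. The Delone–Faddeev multiplication table [9] then gives integers $c_i$ with
$$\alpha\alpha'=-c_0c_3,\qquad\alpha^2=-c_0c_2+c_1\alpha-c_0\alpha'.$$
Hence $M=n^3|c_0|$ and
$$f(r+nX)=n^3(X^3-c_1X^2+c_0c_2X-c_0^2c_3).$$
The congruences hold with $q=n|c_0|$. The order is spanned by $1$, $\alpha$ and $(\alpha^2-\operatorname{tr}(\alpha)\alpha)/c_0$. This lattice is unchanged when $\alpha$ is translated by $c_0$, so we may reduce $r$ modulo $q$.

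If $p^k\,\|\,q$, then $r$ lies within $p$-adic distance $p^{-2k/3}$ of a root of $f$ in $\overline{\mathbb Q}_p$. This leaves at most $3p^{k/3}$ classes modulo $p^k$, which gives the count of overorders. Since $M^2\mid\operatorname{disc}u$, (2.1) follows. ∎

## 3. Units satisfying a three-term relation

**Lemma 6.** *(a) For admissible $\mathbf a$, the monic integer cubics for which $\ell_1,\ell_2$ have norm $1$ form a nonempty progression $g_0+\mathbb Z\ell_1\ell_2$.*

*(b) Let $(u_0,u_1,u_2)=(1,u,w)$ be distinct elements of $U(O)$ that are linearly dependent over $\mathbb Q$. There are a unique admissible $\mathbf a$ and a unique $t$ such that $u=\ell_1(\theta)$ and $w=\ell_2(\theta)$ for a root $\theta$ of $g_t$. Moreover $\mathbb Z[\theta]=\mathbb Z[u,w]$, and $\Delta=\operatorname{disc}g_t$ satisfies*
$$|a_k|^3\sqrt\Delta\le8T^{\|\operatorname{Log}(u_i/u_j)\|}\qquad(\{i,j,k\}=\{0,1,2\}).\tag{3.1}$$

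*Proof.* (a) The difference of two such cubics vanishes at the distinct roots of the primitive polynomials $\ell_1,\ell_2$. So it lies in $\mathbb Z\ell_1\ell_2$. Conversely, adding a multiple of $\ell_1\ell_2$ preserves both norms.

For existence, associate to $g$ its norm form on $\mathbb Z+\mathbb ZX\cong\mathbb Z^3/\mathbb Z\mathbf a$. We need an integral cubic form $G$ with $G(1)=G(\ell_1)=G(\ell_2)=1$. This is a linear system, so it suffices to solve it over each $\mathbb Z_p$. By symmetry assume $p\nmid a_1a_2$. Then $1,\ell_1$ is a $\mathbb Z_p$-basis. Take $G(y+z\ell_1)=y^3+cyz^2+z^3$. The remaining condition is $ca_0a_1^2=-\sum a_i^3$, which is soluble by admissibility.

(b) Take a primitive relation $\sum a_iu_i=0$. No $a_i$ vanishes, because the only rational unit of norm $1$ is $1$. Fix the sign by $P>0$. A prime dividing two of the $a_i$ divides the third, so they are pairwise coprime. Taking norms in $a_iu_i\equiv-a_ju_j\pmod{a_k}$ gives $a_k\mid a_i^3+a_j^3$. So $\mathbf a$ is admissible.

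The element $\theta=(u-b_1)/a_2=(b_2-w)/a_1$ lies in $\mathbb Z+\mathbb Zu+\mathbb Zw$, since $(a_1,a_2)=1$. Its minimal polynomial is some $g_t$, by (a). Finally $[\mathbb Z[\theta]:\mathbb Z[u]]=|a_2|^3$, so (1.2) gives (3.1) for $k=2$. The other cases follow by symmetry, since $\mathbb Z[\theta]$ is the ring generated by all the ratios $u_i/u_j$. ∎

For fixed $\mathbf a$, increasing $t$ by one adds $a_2^2Y(a_0+a_1Y)$ to the characteristic polynomial of $u=\ell_1(\theta)$. Consequently
$$\#\{t:|\operatorname{tr}u|\le A,\ |\operatorname{tr}u^{-1}|\le B\}\ll1+\sqrt{AB/|a_0a_1|}.\tag{3.2}$$

To locate the roots, put $\psi=-a_1u/a_0$, so that $1-\psi=-a_2w/a_0$. Let $F$ be $a_0^3$ times the characteristic polynomial of $\psi$. Then $F(0)=a_1^3$ and $F(1)=-a_2^3$, so
$$F(Y)=a_0^3Y^2(Y-1)+a_1^3(1-Y)-a_2^3Y+\kappa Y(1-Y)$$
for some $\kappa$. From $F(-a_1\ell_1/a_0)=-(a_1a_2)^3g_t$ we get $\kappa=\kappa_0+P^2t$ and $\operatorname{disc}F=P^6\Delta$. We normalize $g_0$ so that $0\le\kappa_0<P^2$. In particular
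$$\sqrt{|\Delta|}\ll P(|t|+P)^2.\tag{3.3}$$

Put
$$\lambda_i=\log|P^2t/a_i^3|,\qquad V=\tfrac12\sum_{i<j}\log^2|a_i/a_j|\le\log^2P.$$

**Lemma 7.** *Suppose $|t|/P$ exceeds a sufficiently large absolute constant. Then $g_t$ is irreducible and totally real, and*
$$\sqrt\Delta=Pt^2\bigl(1+O(P/|t|)\bigr).$$
*The embeddings can be numbered $0,1,2$ so that, with $e_i$ the coordinate vectors,*
$$\bigl(\log|u_i^{(j)}/u_k^{(j)}|\bigr)_j\equiv\lambda_ke_k-\lambda_ie_i+O(P/|t|)\pmod{\mathbb R(1,1,1)}.\tag{3.4}$$
*The regulator of the pair $u,w$ is*
$$R_{\mathbf a,t}=\log^2|Pt|-V+O(P|t|^{-1}\log|t|).\tag{3.5}$$

*Proof.* In this proof, $\approx$ means equality up to a factor $1+O(P/|t|)$. Since $|a_i^3/\kappa|\ll P/|t|$, the intermediate value theorem gives roots of $F$ with
$$\psi^{(0)}\approx\kappa/a_0^3,\qquad\psi^{(1)}\approx-a_1^3/\kappa,\qquad1-\psi^{(2)}\approx a_2^3/\kappa.$$
Thus $\sqrt{\operatorname{disc}F}\approx\kappa^2$, and $|a_ju_j^{(j)}|\approx e^{-\lambda_j}|a_iu_i^{(j)}|$ for $i\ne j$. This gives the formula for $\Delta$ and (3.4).

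It also gives $|u_j^{(j)}/u_i^{(j)}|\ll1/|t|$. At a rational root of $g_t$ all three units would be $\pm1$. So $g_t$ is irreducible.

By (3.4), the regulator is $\frac13(\lambda_0\lambda_1+\lambda_1\lambda_2+\lambda_2\lambda_0)$ up to the stated error. This expression equals $\log^2|Pt|-V$. ∎

## 4. Three lemmas on orders with small units

For $v,v'\in\mathfrak a$ put $\tau(v,v')=\max_{i\ne j}(v_i+v'_j)$.

**Lemma 8.** *Let $\Lambda\subset\mathfrak a$ be a lattice of covolume $\rho\le1$. Let $v$ be a nonzero vector of least norm $\mu=\|v\|$, with coordinates ordered so that $v_1\ge v_2\ge v_3$. There is a basis $v,v'$ of $\Lambda$ with the following properties.*

*(a) $\mu\le2\sqrt\rho$, and $\min(v_1-v_2,v_2-v_3)\ge\mu-3/\mu$.*

*(b) Each of $\|v'\|$, $\|v'-v\|$ and $\tau(v,v')+\tau(-v,-v')$ is at most $\mu+3/\mu$.*

*(c) If $\mu\ge2-\eta$ with $\eta$ small, then $v=(1,0,-1)+O(\sqrt\eta)$ and $v'=(0,1,-1)+O(\sqrt\eta)$.*

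Together with (1.2), the first inequality is essentially Cusick's regulator bound [1].

*Proof.* Put $d_1=v_1-v_2$ and $d_2=v_2-v_3$, so that $d_1+d_2=\mu$. Choose the second basis vector in the form
$$v'=\vartheta v+\nu(-\tfrac13,\tfrac23,-\tfrac13),\qquad0\le\vartheta<1,\quad\nu>0.$$
Then $\rho=\mu\nu/3$, so $\nu\le3/\mu$.

Part (a) is clear if $\mu\le\nu$. Suppose $\mu>\nu$. We have
$$\mu\le\|v'\|=\max(|\vartheta d_1-\nu|,\ \vartheta d_2+\nu,\ \vartheta\mu),$$
which forces $\vartheta d_2\ge\mu-\nu$. In particular $\vartheta>0$. Likewise $\|v'-v\|\ge\mu$ forces $(1-\vartheta)d_1\ge\mu-\nu$. Hence
$$(\mu-\nu)^2\le\vartheta(1-\vartheta)d_1d_2\le\mu^2/16.\tag{4.1}$$
So $\nu\ge3\mu/4$, and (a) follows.

If $\mu\ge2-\eta$, then $\nu=3/2+O(\eta)$, and both ends of (4.1) are $1/4+O(\eta)$. Thus $\vartheta=1/2+O(\sqrt\eta)$ and $d_i=1+O(\sqrt\eta)$. This proves (c).

The first two bounds in (b) follow from the triangle inequality. Next, $\tau(v,v')$ is the largest of $v_2+v_1'$, $v_1+v_2'$ and $v_1+v_3'$, and this is $v_1+v_2'$. Also $\tau(-v,-v')$ is the largest of $-v_3-v_1'$, $-v_3-v_2'$ and $-v_2-v_3'$. The sum is therefore
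$$\max(\mu+\nu-\vartheta d_1,\ \mu,\ d_1+\vartheta d_2+\nu)\le\mu+\nu.\qquad∎$$

The next lemma counts orders through one unit. Let $\mathcal N(A,B,Q)$ be the number of integer quadruples $(a,b,q,r)$ with $|a|\le A$, $|b|\le B$, $Q\le q<2Q$ and $0\le r<q$ such that
$$f=X^3-aX^2+bX-1\quad\text{satisfies}\quad q^2\mid f(r),\quad q\mid f'(r).$$

**Lemma 9.** *(a) For $Q\ge1$, $\mathcal N(A,B,Q)\ll Q^2+AQ+B+AB/Q$.*

*(b) If $A,B,Q\le T^{1.001}$ and $Q\ge T^{1/4}$, then $\mathcal N(A,B,Q)\ll T^{1.99}$.*

*Proof.* (a) Necessarily $(r,q)=1$. Given $q$ and $r$, the congruence $rf'(r)-f(r)=2r^3-ar^2+1\equiv0$ fixes $a$ modulo $q$. Then $q^2\mid f(r)$ fixes $b$ modulo $q^2$. So $\mathcal N\ll Q^2(1+A/Q)(1+B/Q^2)$.

(b) If $Q^{67/66}<T^{1.001}$, part (a) suffices. Otherwise $A,B\le EQ$ with $E=Q^{1/66}$. We prove by a gap principle that $\mathcal N\ll Q^{131/66}$, which is enough.

Call $(q,r)$ *good* if it occurs in a quadruple. Each good pair occurs in $O(E^2)$ quadruples. Choose one of them, write $rs-qz=1$ with $0\le s<q$, and put $\vartheta=s/q$. The congruences modulo $q$ give
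$$a=2r+s^2-qj,\qquad b=r^2+2s-qk$$
with integers $j,k$. Substitution yields $f(r)=-(rs-1)^2+qr(jr-k)$. Hence $jr\equiv k\pmod q$, so $j=ks-ql$ for an integer $l$. Therefore
$$k=r^2/q+O(E),\qquad k\vartheta-l=\vartheta^2+O(E/Q).\tag{4.2}$$

Put $H=E^3$. Suppose that a different good pair, with primed data, has $|\vartheta-\vartheta'|\le H/Q^2$. By (4.2), each of the vectors
$$(q',s'),\qquad(r',z'),\qquad(k-k',l-l')$$
is an integer vector $(y,y')$ with $y\ll Q$ and $y\vartheta-y'\ll H/Q$. Write such a vector as $m(q,s)+n(r,z)$ with integers $m,n$. Then $y\vartheta-y'=n/q$, so $n\ll H$, and then $m\ll H$. Thus
$$q'=m_1q+n_1r,\qquad r'=m_2q+n_2r,\qquad k-k'=m_3q+n_3r,$$
with all coefficients $O(H)$. Distinct good pairs have distinct $\vartheta$, so $n_1\ne0$.

The first relation in (4.2) gives $r^2/q-r'^2/q'-(k-k')\ll E$. Multiplying by $q'/q^2$, we see that the polynomial
$$(X^2-m_3-n_3X)(m_1+n_1X)-(m_2+n_2X)^2$$
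is $O(E/Q)$ at $X=r/q$. It is a cubic with nonzero integer leading coefficient. So $r/q$ is within $O((E/Q)^{1/3})$ of one of its roots. There are $O(H^6)$ such cubics. Hence $O(H^6E^{1/3}Q^{5/3})$ good pairs have such a neighbour.

The other good pairs have $H/Q^2$-separated values of $\vartheta$, so there are $O(Q^2/H)$ of them. Altogether
$$\mathcal N\ll E^2(Q^2E^{-3}+E^{19}Q^{5/3})\ll Q^{131/66}.\qquad∎$$

The third lemma uses both units. For $\alpha_1,\alpha_2,\alpha_3\in O$ put
$$[\alpha_1,\alpha_2,\alpha_3]=\det(\alpha_i^{(j)})/\sqrt{D(O)}\in\mathbb Z.$$
To a basis $u,w$ of $U(O)$ attach the integers
$$m=[1,u,u^2]\ne0,\qquad y_n=[1,u,u^nw],\qquad z_n=[1,u^{-1},u^{-n}w^{-1}].$$

**Lemma 10.** *The number of orders with a basis $u,w$ of $U(O)$ such that $|my_0z_0|\le Y$, and $y_nz_n\neq0$ for $n=-1,0,1$, is $O_\varepsilon(Y^{1+\varepsilon})$.*

*Proof.* We claim that
$$y_{n-1}y_{n+1}-y_n^2=mz_n,\qquad z_{n-1}z_{n+1}-z_n^2=-my_n.\tag{4.3}$$
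For this computation write conjugates with subscripts, and put $(c_1,c_2,c_3)=(u_3-u_2,\,u_1-u_3,\,u_2-u_1)$. Then $\sqrt D\,y_n=\sum c_jw_ju_j^n$ and $\sqrt D\,m=-c_1c_2c_3$. Since $u,w$ have norm one,
$$D(y_{n-1}y_{n+1}-y_n^2)=\sum_{i<j}c_ic_jw_iw_j(u_iu_j)^{n-1}(u_i-u_j)^2=c_1c_2c_3\sum_kc_kw_k^{-1}u_k^{1-n}.$$
The last sum is $\sqrt D\,[1,u,u^{1-n}w^{-1}]=-\sqrt D\,z_n$. This proves the first identity. Inverting $u$ and $w$ changes the sign of $m$ and gives the second.

Fix $m,y_0,z_0$. By (4.3) and the nonvanishing hypothesis, there are $O(Y^\varepsilon)$ choices of $y_{\pm1},z_{\pm1}$. These determine $y_{\pm2}$.

Let $X^3-aX^2+bX-1$ be the minimal polynomial of $u$. The equations $y_{n+1}-ay_n+by_{n-1}-y_{n-2}=0$ for $n=0,1$ have determinant $\pm mz_0\ne0$, so they determine $a,b$. Next, $y_n/m$ is the coefficient of $u^2$ when $u^nw$ is written in the basis $1,u,u^2$. Three consecutive values of this nonzero linear functional determine $w$. So the ring $\mathbb Z[u,w]$ is determined.

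The index $d=[O:\mathbb Z[u,w]]$ divides $m$, $y_0$ and $z_0$. For given $d$ there are thus $O(Y^{1+\varepsilon}d^{-3})$ choices of $(m,y_0,z_0)$. The rank two lattice $\mathbb Z[u,w]/\mathbb Z$ has $O(d^{1+\varepsilon})$ overlattices of index $d$. Summing over $d$ completes the proof. ∎

## 5. Almost all classes come from three-term relations

For $\xi>0$, call $O$ *$\xi$-simple* if $U(O)$ has a basis $u,w$ with $a_0+a_1u+a_2w=0$, where $\mathbf a$ is admissible and $P(\mathbf a)\le T^\xi$.

**Proposition 11.** *For every $\xi>0$ there is $\eta'>0$ such that*
$$\sum_{\substack{R(O)\le x\\ O\text{ not }\xi\text{-simple}}}\sqrt{D(O)}\ll T^{3-\eta'}.$$

*Proof.* All orders in this proof are among those being summed. Say that a set of them *has exponent* $E$ if it contributes at most $T^{E+o(1)}$. Fix $\eta>0$, sufficiently small both absolutely and in terms of $\xi$.

For each order choose a basis $u,w$ of $U(O)$ whose logarithms $v,v'$ are as in Lemma 8. Put $\mu=\|v\|\le2$ and $\sqrt{D(O)}=T^\delta$. Then $\delta\le\mu+o(1)$ by (1.2). Splitting into $T^{o(1)}$ cases, we may fix $\delta$ and $v$ to within $1/\log T$. Other parameters will be split dyadically in the same way.

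**Step 0: relations with two opposite coefficients.** Suppose that some basis of $U(O)$ satisfies a three-term relation with $a_i=-a_j$. These two coefficients are $\pm1$. Dividing by the third unit gives a basis $\theta,\theta-k$ with $k\in\mathbb Z$. The minimal polynomial of $\theta$ takes the value $-1$ at $0$ and at $k$, so it is
$$X(X-k)(X-k')-1.$$
Any two of $\theta,\theta-k,\theta-k'$ form a basis, since their product is $1$. In particular $0,k,k'$ are distinct. Translate and relabel so that $0$ and $k>0$ are the closest two.

Write $k=T^\alpha$ and $|k'|=T^{\alpha'}$. Since $O$ is not $\xi$-simple, $\alpha'\ge\alpha>\xi$. The roots are within $o(1)$ of $0,k,k'$. Hence $\sqrt{\operatorname{disc}\theta}\asymp T^{\alpha+2\alpha'}$, and up to $o(1)$,
$$\operatorname{Log}\theta=(-\alpha-\alpha',\alpha,\alpha'),\qquad\operatorname{Log}(\theta-k)=(\alpha,-\alpha-\alpha',\alpha').$$
The regulator bound gives $(\alpha+\alpha')^2-\alpha^2\le1+o(1)$. Up to $o(1)$, it follows that $\alpha\le1/\sqrt3$ and $\alpha+\alpha'\le1+\alpha^2/2$. Summing over $k,k'$ and using (2.1), we find that these orders have exponent
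$$2\alpha+3\alpha'\le3-\alpha+\tfrac32\alpha^2\le3-\xi/8.$$

We discard them. In every remaining relation on a basis, $a_k$ divides the nonzero integer $a_i^3+a_j^3$. So *any two coefficients of size $T^{O(1)}$ leave $T^{o(1)}$ choices for the third.*

**Step 1: $\delta\le1-\eta$.** By Davenport [4] and the correspondence of [9], there are $O(Y)$ orders of discriminant at most $Y$. So the exponent is $3-3\eta$.

**Step 2: $1-\eta<\delta\le5/4$ and $\mu\le2-\eta$.** Apply Lemma 5 to $u$ or to $u^{-1}$. The index of the ring they generate is $M\ll T^{\mu-\delta}$. For $q\asymp Q$, the number of orders is at most $T^{o(1)}\mathcal N(A,B,Q)$, where
$$A=3T^{\min(v_1,-v_3)}\ll T^{\mu/2},\qquad B=3T^{\max(v_1,-v_3)}\ll T^{2\mu/3},$$
and $M^{1/3}\ll Q\le M$. Note that $AB=9T^\mu$.

The first three terms of Lemma 9(a) give the exponents $2\mu-\delta$, $3\mu/2$ and $2\mu/3+\delta$. Each is at most $3-\eta$. The fourth term gives $\mu+\delta-\log_TQ$, which is at most $2.99$ if $\mu\le1.74$.

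If $\mu>1.74$, Lemma 8(a) shows that the coordinates of $v$ differ by at least $0.015$. Then $\sqrt{\operatorname{disc}u}\asymp T^\mu$, so $Q\gg T^{(\mu-\delta)/3}$. The fourth exponent is then at most $(2\mu+4\delta)/3\le3-2\eta/3$.

**Step 3: $\delta>5/4$ and $\mu\le2-\eta$.** Here $\mu\ge1$, so
$$\mu+3/\mu\le4,\qquad2\mu+3/\mu\le11/2-\eta.$$
Expanding the determinants and using Lemma 8(b), we get
$$|my_0z_0|\ll T^{\mu+\tau(v,v')+\tau(-v,-v')-3\delta}\le T^{11/2-\eta-3\delta}.$$
By Lemma 10, the orders with $y_nz_n\ne0$ for $|n|\le1$ have exponent $11/2-\eta-2\delta\le3-\eta$.

For each other order, the units $1,u,u^nw$, or their inverses, are linearly dependent for some $|n|\le1$. Their logarithms form a triangle with one side $\pm v$ and another side $\pm v'$ or $\pm(v'-v)$. Divide by the unit at the common vertex of these sides. We obtain a basis $\tilde u,\tilde w$ to which Lemma 6 applies, with $\operatorname{Log}\tilde u=\pm v$ and $\|\operatorname{Log}\tilde w\|\le4$.

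Since $\sqrt\Delta\ge T^\delta$, (3.1) gives
$$\sqrt\Delta\ll T^\mu|a_2|^{-3},\qquad|a_1|\ll T^{11/12},\qquad|a_2|\ll T^{1/4}.$$
By (2.1) and (3.2), these orders contribute at most
$$T^{o(1)}\sum_{\mathbf a}\frac{T^\mu}{|a_2|^3}\Bigl(1+\frac{T^{\mu/2}}{\min(|a_0|,|a_1|)}\Bigr)\ll T^{o(1)}\bigl(T^{\mu+11/12}+T^{3\mu/2}\bigr).$$
Here we used Step 0. For the first term we summed over $a_2$ and $a_1$. For the second we summed over $a_2$ and whichever of $a_0,a_1$ is smaller in absolute value. Both exponents are at most $3-\eta$.

**Step 4: $\mu>2-\eta$ and $1-\eta<\delta\le1.005$.** Use the notation of Step 2. By Lemma 8(c), $A,B\le T^{1.001}$ and $M\asymp T^{\mu-\delta}$. Hence $T^{1/4}\le Q\le T^{1.001}$. Lemma 9(b) gives the exponent $1.99+\delta\le2.995$.

**Step 5: $\mu>2-\eta$ and $\delta>1.005$.** By Lemma 8(c), $\tau(-v,-v')=1+O(\sqrt\eta)$. Thus $|z_0|<1$, so $z_0=0$, and Lemma 6 applies to $1,u^{-1},w^{-1}$. All three sides of this triangle have norm $2+O(\sqrt\eta)$.

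Put $H=\max|a_i|$. Then $\sqrt\Delta\ll T^{2+O(\sqrt\eta)}H^{-3}$ by (3.1). Also $H>T^{\xi/3}$, since $O$ is not $\xi$-simple. A dyadic range of $H$ contains at most $H^2T^{o(1)}$ triples, and each allows $O(T)$ values of $t$ by (3.2). By (2.1), the exponent is $3-\xi/3+O(\sqrt\eta)<3$.

These cases cover all orders. ∎

## 6. Mean values along the families

Fix an admissible $\mathbf a$. When $g_t$ is irreducible and totally real, with root $\theta$, put
$$\mathcal L_t(s)=\sum_{O\supseteq\mathbb Z[\theta]}\gamma(O)\,[O:\mathbb Z[\theta]]^{-s}L(s,O)=\sum_{n\ge1}c_n(t)n^{-s}.$$
By Lemma 4,
$$\sum_{O\supseteq\mathbb Z[\theta]}h(O)R(O)=\tfrac14\sqrt\Delta\,\mathcal L_t(1).\tag{6.1}$$

We use the zero density theorem of Thorner and Zaman [18, Theorem 1.2]. Consider the normalized unitary cuspidal representations of $\mathrm{GL}_n$ over $\mathbb Q$ of analytic conductor at most $Q$. For $Q,H\ge1$ and $0\le c\le1$, their $L$-functions have in total $O_n((QH)^{10^7n^4c})$ zeros with $\Re s>1-c$ and $|\Im s|\le H$. The use of density theorems in such families is standard; compare Duke [10].

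**Proposition 12.** *We have $\beta(\mathbf a)\asymp1$ uniformly. There is an absolute $\eta_0>0$ such that, for $P\le T^{1/100}$ and every interval $I\subset\{T^{2/3}\le|t|\le T\}$,*
$$\sum_{t\in I}\mathcal L_t(1)=\beta(\mathbf a)|I|+O(T^{1-\eta_0}),\qquad\sum_{t\in I}\mathcal L_t(1)^2\ll T.$$
*For $\mathbf a=(1,1,1)$, the same holds with $\beta^{\rm cyc}$ if only $\sigma$-stable orders are included.*

*Proof.* **The coefficients.** The series $\mathcal L_t$ has an Euler product. We have $\gamma_p(O)=1$ unless $p\mid[O:\mathbb Z[\theta]]$, and the coefficients of $L(s,O)$ are bounded by the divisor function. So Lemma 5 gives $c_n(t)\ll n^{1/3+\varepsilon}$.

The coefficient $c_n(t)$ depends only on $t$ modulo $n^3$. To see this, identify $\mathbb Z[\theta]$ with $\mathbb Z^3$ by the power basis. Changing $t$ by a multiple of $n^3$ changes the product of two elements of $n^{-1}\mathbb Z^3$ by an element of $n\mathbb Z^3$. So it changes neither the overorders $O$ of index dividing $n$ nor the rings $O/nO$. Stability under $\sigma$ is also preserved, because the matrix of $\sigma$ has entries in $\mathbb Z[t]$.

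Let $\bar c_n$ be the mean of $c_n(t)$ over a period. It is multiplicative, and $\beta_p=\sum_j\bar c_{p^j}p^{-j}$.

We claim that $\bar c_p\ll1/p$. Put $\ell=\ell_1\ell_2$. It is a unit modulo $g_t$, so $\ell$ and $g_t$ have no common root modulo $p$. Each $r\in\mathbb F_p$ with $\ell(r)\ne0$ is a root of $g_t$ for exactly one $t\in\mathbb F_p$. The mean number of roots is therefore $1+O(1/p)$.

A multiple root of $g_t$ is a root of $g_0'\ell-g_0\ell'$. This polynomial has degree at most four and is nonzero modulo every $p>3$. So $g_t$ is separable modulo $p$ for all but $O(1)$ residues $t$. For those residues, $c_p(t)$ is the number of roots minus one. The claim follows.

Consequently
$$\sum_n|\bar c_n|n^{-9/10}\ll1,\qquad\beta_p=1+O(p^{-1.3}).\tag{6.2}$$
Since $\beta_p\ge1-1/p$ by definition, $\beta(\mathbf a)\asymp1$.

**A short approximation.** The field $K=\mathbb Q(\theta)$ has $D_K\le T^5$. The function $L_K=\zeta_K/\zeta$ is either a product of two Dirichlet $L$-functions or a cuspidal dihedral $\mathrm{GL}_2$ $L$-function. The conductors are $O(D_K)$, and each of these representations determines $K$.

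By the density theorem there is a small absolute $c>0$ such that, apart from $O(T^{1/2})$ fields, $L_K$ has no zero in $\Re s>1-2c$, $|\Im s|\le T$. For the other fields, the Borel–Carathéodory and three circles theorems give $L_K(s)\ll T^{o(1)}$ in $\Re s\ge1-c$, $|\Im s|\le T/2$. By (2.1), the same bound holds for $\mathcal L_t(s)$.

Put $N=T^{1/10}$. Shifting the contour in $\frac1{2\pi i}\int\mathcal L_t(1+s)\Gamma(s)N^s\,ds$ gives
$$\mathcal L_t(1)=S(t)+O(T^{-c/20}),\qquad S(t)=\sum_n\frac{c_n(t)}ne^{-n/N}.$$

A given field arises from $O(\log^2T)$ values of $t$. Indeed, $t$ is determined by the unit $u$, which has $\|\operatorname{Log}u\|\ll1$ by (3.4), while nontrivial units have $\|\operatorname{Log}(\cdot)\|\gg1/\log T$. So there are at most $T^{1/2+o(1)}$ exceptional $t$. For them we use $\mathcal L_t(1)\ll T^{o(1)}$ and $S(t)\ll N^{1/3+\varepsilon}$. Their contribution to all sums considered is $O(T^{0.6})$.

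**Averaging.** By periodicity, $\sum_{t\in I}c_n(t)=\bar c_n|I|+O(n^{10/3+\varepsilon})$. With (6.2) this gives
$$\sum_{t\in I}S(t)=|I|\bigl(\beta(\mathbf a)+O(N^{-1/10})\bigr)+O(N^{10/3+\varepsilon}).$$
This proves the first formula. Similarly,
$$\sum_{t\in I}S(t)^2\ll T\sum_{n,n'}\frac{|\overline{c_nc_{n'}}|}{nn'}+N^{20/3+\varepsilon},$$
where the bar again denotes the mean. The double sum is $\prod_p(1+O(p^{-1.3}))$, which proves the second. ∎

## 7. Proofs of Theorems 1 and 2

Fix $0<\xi\le\min(1/100,\eta_0/4)$. There are at most $T^{\xi+o(1)}$ admissible triples with $P\le T^\xi$. Put
$$Y_{\mathbf a}=e^{\sqrt{x+V}}/P\in[T^{1-\xi},T].$$
For $|t|\ge T^{2/3}$, (3.5) shows that the condition $R_{\mathbf a,t}\le x$ agrees with $|t|\le Y_{\mathbf a}$, except when $|t|$ is within $O(T^{1/2})$ of $Y_{\mathbf a}$.

Let $\mathcal T$ be the set of triples $(\mathbf a,t,O)$ with
$$P\le T^\xi,\qquad|t|\ge T^{2/3},\qquad R_{\mathbf a,t}\le x,\qquad O\supseteq\mathbb Z[X]/(g_t).$$
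Call an order *large* if $\sqrt{D(O)}\ge T^{3/2}$.

**Orders that are not large.** Such an overorder of $\mathbb Z[\theta]$, of index $M$, has $\sqrt{D(O)}\le T^{3/4}\Delta^{1/4}M^{-1/2}$. Sum over all $P\le T^\xi$ and $|t|\le2T$, using (2.1) and (3.3). The total of the class numbers is at most
$$T^{11/4+3\xi/2+o(1)}\ll T^{2.8}.$$
So orders that are not large are negligible, both in $\mathcal T$ and among the $\xi$-simple orders with $R(O)\le x$.

**Large orders.** If $O$ is large and $(\mathbf a,t,O)\in\mathcal T$, then $u,w$ is a basis of $U(O)$. Otherwise $R(O)\le x/2$, and Lemma 8(a) with (1.2) would give $\sqrt{D(O)}\le8T^{\sqrt2}$. Conversely, let $O$ be large and $\xi$-simple with $R(O)\le x$. Every basis satisfying a relation with $P\le T^\xi$ has $|t|\ge T^{2/3}$ by (3.3), so it gives an element of $\mathcal T$.

*There are exactly six such ordered bases.* One triple $(u_0,u_1,u_2)$ gives the six bases $(u_j/u_i,u_k/u_i)$. Suppose $(u_0',u_1',u_2')$ is another triple, reordered so that (3.4) holds with the same numbering of the embeddings. Both triples have regulator $R(O)$. So (3.5) gives
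$$\bigl|\log|Pt|-\log|P't'|\bigr|\le\xi\sqrt x+o(1).$$
Since $|\lambda_i-\log|Pt||\le2\log P$, it follows that $|\lambda_i-\lambda_i'|\le5\xi\sqrt x+o(1)$. By (3.4),
$$\|\operatorname{Log}(u_i/u_0)-\operatorname{Log}(u_i'/u_0')\|\le10\xi+o(1).$$
As $O$ is large, (1.2) forces $u_i/u_0=u_i'/u_0'$. This proves the assertion.

The group $\operatorname{Aut}O$ acts freely on these six bases. So the isomorphism class of $O$ occurs $6/|\operatorname{Aut}O|$ times in $\mathcal T$.

An automorphism of order three permutes $u_0,u_1,u_2$ cyclically, up to a common factor, and preserves their relation. This forces $\mathbf a=(1,1,1)$. So $|\operatorname{Aut}O|=3$ exactly when $\mathbf a=(1,1,1)$ and $O$ is $\sigma$-stable.

Periodic tori correspond to isomorphism classes of triples consisting of a field, a homothety class of lattices in it, and a numbering of its embeddings [11]. The period lattice is the logarithmic unit lattice of the multiplier ring. Thus $O$ accounts for $6h(O)/|\operatorname{Aut}O|$ tori, each of volume $R(O)$. Proposition 11 and Lemma 4 now give, for some $\eta>0$,
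$$\begin{aligned}
\#\{\text{tori of volume}\le x\}&=\sum_{\mathcal T}h(O)+O(T^{3-\eta}),\\
\sum_{R(O)\le x}h(O)&=\frac16\sum_{\mathcal T}|\operatorname{Aut}O|\,h(O)+O(T^{3-\eta}).
\end{aligned}\tag{7.1}$$

**Evaluation.** In $\mathcal T$ we have $R(O)\le R_{\mathbf a,t}$, with equality for large $O$. We may therefore replace $h(O)$ by $h(O)R(O)/R_{\mathbf a,t}$. Apply (6.1), Lemma 7, Proposition 12 and partial summation. After decreasing $\eta$, we obtain
$$\sum_{\mathcal T}h(O)=\sum_{P(\mathbf a)\le T^\xi}2\beta(\mathbf a)\int_{T^{2/3}}^{Y_{\mathbf a}}\frac{Pt^2\,dt}{4(\log^2(Pt)-V)}+O(T^{3-\eta}).\tag{7.2}$$
The factor $2$ accounts for the sign of $t$. The errors from Proposition 12 total $T^{3+2\xi-\eta_0+o(1)}$. Those from Lemma 7 and the endpoints total $T^{5/2+2\xi+o(1)}$.

In the range of integration, $\log^2(Pt)-V$ is $\gg x$ and equals $x+O(\sqrt x\log(Y_{\mathbf a}/t))$. The term for $\mathbf a$ is therefore
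$$\beta(\mathbf a)\frac{PY_{\mathbf a}^3}{6x}\bigl(1+O(x^{-1/2})\bigr).$$
Also $0\le\sqrt{x+V}-\sqrt x\le V/(2\sqrt x)\le\frac\xi2\log P$. Hence
$$PY_{\mathbf a}^3=\frac{T^3}{P^2}\Bigl(1+O\bigl(x^{-1/2}P^{3\xi/2}\log^2P\bigr)\Bigr).$$
There are $O(P^\varepsilon)$ triples with a given $P$. So these errors are summable, and the sum over $\mathbf a$ may be completed. We get
$$\sum_{\mathcal T}h(O)=C_{\rm tor}\frac{T^3}x\bigl(1+O(x^{-1/2})\bigr).$$

In the same way, the $\sigma$-stable orders with $\mathbf a=(1,1,1)$ contribute $\beta^{\rm cyc}T^3(1+O(x^{-1/2}))/(6x)$. Substitution in (7.1) proves both asymptotic formulas.

Finally, (3.4) shows that the unit lattice of every large order in $\mathcal T$ is, up to homothety, within $O(\xi)$ of the lattice generated by the $e_k-e_i$. Since $\xi$ may be arbitrarily small, the statement about shapes follows. ∎

## 8. Proof of Theorem 3

Fix $\mathbf a$; implied constants may now depend on it. Let $\mathcal L_t^{\max}(1)$ be the term $O=O_K$ of $\mathcal L_t(1)$. Let $\beta_p^{\max}>0$ be the contribution of the maximal order to $\beta_p$.

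Suppose $p$ is large and $\mathbb Z[\theta]$ is not maximal at $p$. By Lemma 5 there is $r$ with $p^2\mid g_t(r)$ and $p\mid g_t'(r)$. For $\phi=g_0/(\ell_1\ell_2)$ this says
$$t\equiv\phi(r)\pmod{p^2},\qquad\phi'(r)\equiv0\pmod p.$$
Apply Hensel's lemma to the product of the distinct irreducible factors of the numerator of $\phi'$. It gives a critical point $r_0\in\mathbb Z_p$ with $r_0\equiv r\pmod p$. Then $t\equiv\phi(r_0)\pmod{p^2}$, and $\phi(r_0)$ is a root of the quartic polynomial $\Delta(t)$.

So $t$ lies in one of at most four classes modulo $p^2$, and $p^2\mid\pi(t)$ for an irreducible factor $\pi$ of $\Delta$. In particular $\beta_p^{\max}=\beta_p+O(p^{-2})$. Hence $\beta^{\max}(\mathbf a)=\prod_p\beta_p^{\max}$ is positive.

Assume SF($\deg\pi$) for these factors, and let $Z$ be large. Take residue classes modulo a high power of $\prod_{p\le Z}p$. On all but an arbitrarily small proportion of them, the part of $\pi(t)$ composed of primes at most $Z$ is a constant dividing the modulus. Restrict $\pi$ to such a class, divide by that constant, and apply SF. It follows that the $t$ for which $\mathbb Z[\theta]$ is nonmaximal at some $p>Z$ have upper density $O(1/Z)$.

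Let $\mathcal L_t^Z$ be the part of $\mathcal L_t$ coming from orders maximal at all $p\le Z$. Maximality at $p$ depends only on the multiplication table modulo $p^2$. So the proof of Proposition 12 applies, with periods multiplied by $\prod_{p\le Z}p^2$. It shows that $\mathcal L_t^Z(1)$ has mean
$$\prod_{p\le Z}\beta_p^{\max}\prod_{p>Z}\beta_p.$$

The difference $\mathcal L_t^Z(1)-\mathcal L_t^{\max}(1)$ lies between $0$ and $\mathcal L_t(1)$, and vanishes outside a set of upper density $O(1/Z)$. By Cauchy–Schwarz and the second moment bound in Proposition 12, its upper mean is $O(Z^{-1/2})$. Letting $Z\to\infty$, we find that $\mathcal L_t^{\max}(1)$ has mean $\beta^{\max}(\mathbf a)$.

By partial summation as in §7, the maximal orders with this $\mathbf a$ contribute
$$\bigl(\beta^{\max}(\mathbf a)+o(1)\bigr)\frac{T^3}{6P^2x}$$
to $\sum_{\mathcal T}h(O)$. The argument for (7.1) remains valid when both sides are restricted to maximal orders, or to maximal orders of cyclic fields.

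A large maximal order in $\mathcal T$ belongs to a cyclic field exactly when $\mathbf a=(1,1,1)$. In that family $\Delta=(n^2+3n+9)^2$, so only SF(2) is needed. Unconditionally, therefore,
$$\sum_{\substack{K\text{ cyclic}\\R_K\le x}}h_K\sim\frac{\beta^{\max}(1,1,1)}{12}\,\frac{e^{3\sqrt x}}x .$$
Together with the upper bound from Theorem 1, this proves (a).

Given SF(4), the argument applies to every $\mathbf a$. By the estimates following (7.2), the triples with $P>P_0$ contribute $O(P_0^{-1/2}T^3/x+T^{3-\eta})$, with constants independent of $P_0$. Hence
$$\sum_{R_K\le x}h_K\sim\Bigl(\frac1{36}\sum_{\mathbf a}\frac{\beta^{\max}(\mathbf a)}{P(\mathbf a)^2}+\frac{\beta^{\max}(1,1,1)}{18}\Bigr)\frac{e^{3\sqrt x}}x .\qquad∎$$

## References

1. T. W. Cusick, *Lower bounds for regulators*, Lecture Notes in Math. 1068 (1984), 63–73.
2. N.-T. Dang, N. Gargava and J. Li, *Density of shapes of periodic tori in arbitrary rank*, arXiv:2611.39831; for the cubic case see also arXiv:2502.12754.
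3. N.-T. Dang and J. Li, *Equidistribution and counting of periodic tori in the space of Weyl chambers*, Comment. Math. Helv. 101 (2026), 47–113.
4. H. Davenport, *On the class-number of binary cubic forms I*, J. London Math. Soc. 26 (1951).
5. O. David and U. Shapira, *Dirichlet shapes of unit lattices and escape of mass*, Int. Math. Res. Not. 2018, 2810–2843.
6. A. Deitmar, *A prime geodesic theorem for higher rank spaces*, Geom. Funct. Anal. 14 (2004).
7. A. Deitmar, Y. Gon and P. Spilioti, *A prime geodesic theorem for* $\mathrm{SL}_3(\mathbb Z)$, Forum Math. 31 (2019).
8. A. Deitmar and W. Hoffmann, *Asymptotics of class numbers*, Invent. Math. 160 (2005).
9. B. N. Delone and D. K. Faddeev, *The theory of irrationalities of the third degree*, Amer. Math. Soc., 1964.
10. W. Duke, *Number fields with large class groups*, CRM Proc. Lecture Notes 36 (2004).
11. M. Einsiedler, E. Lindenstrauss, Ph. Michel and A. Venkatesh, *Distribution of periodic torus orbits on homogeneous spaces*, Duke Math. J. 148 (2009).
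12. A. Granville, *ABC allows us to count squarefrees*, Int. Math. Res. Not. 1998.
13. C. Hooley, *On the power free values of polynomials*, Mathematika 14 (1967).
14. H. Oh, *Finiteness of compact maximal flats of bounded volume*, Ergodic Theory Dynam. Systems 24 (2004).
15. OpenAI, *Squarefree values of quartics and power-free values of polynomials*, preprint, September 2026, github.com/openai/math.
16. P. Sarnak, *Class numbers of indefinite binary quadratic forms*, J. Number Theory 15 (1982).
17. D. Shanks, *The simplest cubic fields*, Math. Comp. 28 (1974).
18. J. Thorner and A. Zaman, *An unconditional* $\mathrm{GL}_n$ *large sieve*, Adv. Math. 378 (2021); arXiv:1906.07717.
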